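\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\I}{{\bf 1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\dint}{{\rm d}}
\DeclareMathOperator{\BV}{Var}
\DeclareMathOperator{\BC}{Cov}

\begin{document}
\title{Gaussian fluctuations of loop counts:\\ the interchange process, mirror models and a second order variance inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Berry--Esseen bound for the number of cycles of the interchange process on an arbitrary weighted graph at an arbitrary time. Up to logarithmic factors, the bound is the inverse of the standard deviation, which is best possible. Nothing is assumed about the lengths of the cycles, so critical and supercritical times are included. On a regular graph we obtain a central limit theorem as long as the expected number of fixed points exceeds a power of a logarithm. On a discrete torus of side $L$, in any dimension, this covers times up to $L^2$ divided by a power of $\log L$. The bound holds for all loop models built from independent switches, among them the Lorentz mirror model at every density. The proof rests on a second order variance inequality, which we derive from an estimate for sums of decision trees that rarely read the same variable.
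\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview and motivation}

Let $n\ge2$, and attach a rate $w_{uv}=w_{vu}\ge0$ to each pair $\{u,v\}$ of distinct elements of $[n]=\{1,\dots,n\}$. Let $\eta$ be a Poisson process of points $(\{u,v\},s)$, $s\in[0,1)$, with intensity measure $\lambda$ equal to $w_{uv}\,\dint s$ on the pair $\{u,v\}$. Applying the transpositions $(u\,v)$ in the order of their times yields a random permutation $\pi$, the {\em interchange process} at time one. Other times are obtained by scaling the rates. We study the number $F$ of cycles of $\pi$. Equivalently, we study $n-F$, the least number of transpositions with product $\pi$.

The fluctuations of $F$ are understood in some special situations. For a uniform permutation they are Gaussian by Goncharov's theorem \cite{Gon}. On the complete graph, after $cn/2$ transpositions on average, they were determined by Berestycki and Durrett \cite{BD}. For $c>1$ these authors obtained a central limit theorem by comparing cycles with components of the Erd\H{o}s--R\'enyi graph. On a lattice at small times, cycles are confined to subcritical percolation clusters, and the theory of {\em stabilization} \cite{PY} applies.

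The case of a lattice at a general time is different. T\'oth \cite{Toth} conjectured that infinite cycles appear on $\Z^d$ for $d\ge3$. This was proved for $d\ge5$ by Elboim and Sly \cite{ES}; see also the recent preprint \cite{PD}. To our knowledge, no limit law for $F$ has been available in this regime. The obstacle can be seen from the add-one cost
\begin{equation}\label{eq:addone}
D_xF:=F(\eta+\delta_x)-F(\eta)\in\{-1,1\}.
\end{equation}
The new transposition either splits a cycle or merges two cycles. When long cycles are present, deciding which of the two happens requires following them far away from $x$. Thus $D_xF$ is not a local quantity. A comparison with percolation clusters does not help, since on a lattice a positive proportion of the short cycles lie inside the largest cluster.

In this paper we show that $F$ is nevertheless close to Gaussian, on every graph and at every time, once its variance exceeds a power of a logarithm. The main step concerns a discrete model driven by $m$ independent variables $X_1,\dots,X_m$, for which we prove that
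\begin{equation}\label{eq:intro}
\sum_{i=1}^m\BV\big(\BE[(F-\BE F)^2\mid X_i]\big)\le C(\log m)^2\,\BV F .
\end{equation}
Bessel's inequality bounds the left-hand side only by $\BV((F-\BE F)^2)$, which for a nearly Gaussian variable has the order of $(\BV F)^2$. The gain in \eqref{eq:intro} means that the conditional variance of $F$ is almost predictable when the $X_i$ are revealed in random order. This forces a Gaussian law.

\subsection{Main results}

For a random variable $F$ with mean $\mu$ and variance $\sigma^2\in(0,\infty)$, write
$$
d_K(F):=\sup_{z\in\R}\Big|\BP(F\le z)-\Phi\Big(\frac{z-\mu}{\sigma}\Big)\Big|,
$$
where $\Phi$ is the standard normal distribution function. Put $w_u:=\sum_{v\ne u}w_{uv}$, and let $W:=\frac12\sum_uw_u$ be the expected number of transpositions.

\begin{theorem}\label{thm:interchange}
There is an absolute constant $C$ such that, for all $n\ge2$ and all rates with $W>0$, the number $F$ of cycles of $\pi$ satisfies
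$$
d_K(F)\le C\,\big(\log(n+W)\big)^{3/2}\,\frac{\log(2+\sigma)}{\sigma},\qquad\sigma^2=\BV F .
$$
\end{theorem}

Only the logarithms can be improved. Indeed, by Chebyshev's inequality an integer-valued variable has an atom of mass at least $3/(16\sigma+4)$, so that $d_K(F)\ge3/(32\sigma+8)$.

We deduce Theorem \ref{thm:interchange} from a more general statement. Consider a finite $4$-regular multigraph with vertex set $[m]$, where an edge may join a vertex to itself. We call the vertices {\em switches}. The four half-edges at a switch $i$ can be paired in three ways, and we let $X_i$ be a random pairing. We assume that $X_1,\dots,X_m$ are independent. Their laws are arbitrary and may be degenerate. Joining the edges according to the pairings partitions them into closed trails, called {\em loops}. We refer to this as a {\em switch model}.

\begin{theorem}\label{thm:switch}
There is an absolute constant $C$ with the following property. If $F$ is the number of loops in a switch model with $m\ge2$ switches and $\sigma^2=\BV F>0$, then
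$$
d_K(F)\le C\,(\log m)^{3/2}\,\frac{\log(2+\sigma)}{\sigma}.
$$
\end{theorem}

To apply these bounds one needs a lower bound for the variance. Section \ref{sec:variance} provides one for all rates. For regular graphs it takes a simple form.

\begin{proposition}\label{prop:regular}
Assume that $w_u=w\ge1$ for all $u$, and let $f$ be the expected number of fixed points of $\pi$. Then $\BV F\ge f/32$, and for an absolute constant $C$,
$$
d_K(F)\le C\,\big(\log(nw)\big)^{3/2}\,\frac{\log(2+f)}{\sqrt f}.
$$
\end{proposition}

In particular, $F$ is asymptotically normal if $n\to\infty$ and $f\ge(\log(nw))^4$. On the complete graph $f=1+(n-1)e^{-wn/(n-1)}$. Hence the central limit theorem holds there for $1\le w\le\log n-4\log\log n$, which reaches the mixing time to leading order. For lattices we obtain the following.

\begin{proposition}\label{prop:torus}
Let $d\ge1$ and $L\ge3$, and consider the interchange process on the torus $(\Z/L\Z)^d$ with rate $\beta$ on each nearest neighbour edge.
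\begin{itemize}
\item[(i)] There is a constant $C_d$ such that, for $1\le\beta\le L^2$,
$$
d_K(F)\le C_d\,(\log L)^{5/2}\,(\beta/L^2)^{d/4}.
$$
\item[(ii)] For every fixed $\beta>0$, the ratio $\BV F/L^d$ converges to a finite positive limit as $L\to\infty$, and $d_K(F)\le C_{d,\beta}(\log L)^{5/2}L^{-d/2}$.
\end{itemize}
\end{proposition}

In the {\em Lorentz mirror model} of density $p$, each site of $(\Z/L\Z)^2$ independently carries one of the two diagonal mirrors, with probability $p/2$ each, or no mirror. Light travels along the edges and is reflected by the mirrors. This is a switch model whose loops are the light trajectories.

\begin{proposition}\label{prop:mirror}
For every $p\in(0,1]$ there is a constant $C_p$ such that the number $F$ of trajectories satisfies $d_K(F)\le C_p(\log L)^{5/2}/L$ for all $L\ge3$.
\end{proposition}

Our bounds give no information when the variance is at most of order $(\log(n+W))^3$, or $(\log m)^3$ for switch models. In particular, they do not recover Goncharov's theorem. We do not know whether $\sigma\to\infty$ alone implies asymptotic normality.

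\subsection{Further connections with the existing literature}

\noindent(a) {\it Cycles and loops.} Schramm \cite{Sch} identified the law of the macroscopic cycles on the complete graph. Alon and Kozma \cite{AK} used representation theory to study the expected number of cycles of a given length on general graphs. For the mirror model on $\Z^2$ it is conjectured that all trajectories are finite; see \cite{KS,Zer}. Proposition \ref{prop:mirror} does not depend on this conjecture. For $p=1$ the trajectories are percolation interfaces, and a central limit theorem for the number of percolation clusters can be found in \cite{Pen}.

\medskip
\noindent(b) {\it Second order inequalities.} The second order Poincar\'e inequalities of Chatterjee \cite{Cha} and of Last, Peccati and Schulte \cite{LPS} reduce normal approximation to the concentration of a random substitute for the variance. Our argument has the same outline. The bounds in \cite{LPS} involve moments of the second differences $D_xD_yF$, which need not decay when $x$ and $y$ lie on long cycles. Inequality \eqref{eq:intro} retains the cancellations between these differences. In Section \ref{sec:variance} we use the representation of a Poisson process by thinning and superposition, which underlies Mehler's formula in \cite{LPS}. A different way of dispensing with stabilization, applied to planar Euclidean tours, is due to Su \cite{Su}.

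\medskip
\noindent(c) {\it Decision trees.} Sums of functions in which each independent variable is used a bounded number of times are treated in \cite{Fin,GLSS}. There the variables used by each function are fixed in advance, whereas in our Lemma \ref{lem:trees} they are chosen adaptively. Variance bounds for a single decision tree are proved in \cite{OSSS,SS}. The random ordering in our proof is borrowed from Radhakrishnan's proof of Br\'egman's theorem \cite{Rad}. Writing a derivative of the number of clusters as a sum of fluctuations over clusters goes back to Aizenman, Kesten and Newman \cite{AKN}.

\medskip
\noindent(d) {\it Martingales.} Revealing coordinates in random order is one of the localization schemes of Chen and Eldan \cite{CE}. The control of conditional variances by third moments is familiar from Eldan's stochastic localization \cite{Eld}. The Gaussian smoothing and the self-improving estimate in Section \ref{sec:proofs} follow Bolthausen \cite{Bol}.

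\subsection{Plan}

Section \ref{sec:prelim} records the basic properties of switch models and their relation to the interchange process. Inequality \eqref{eq:intro} is proved in Section \ref{sec:second}, and the two theorems in Section \ref{sec:proofs}. Section \ref{sec:variance} deals with lower bounds for variances. Propositions \ref{prop:regular}--\ref{prop:mirror} are proved in Section \ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $C$ denotes an absolute constant that may change from line to line, and $N$ is a standard normal variable independent of everything else.

Consider a switch model. A {\em closed trail} is a closed walk that uses no edge twice, taken up to rotation and reversal. We write $i\in\gamma$ if the closed trail $\gamma$ visits the switch $i$. One passage through $i$ determines a pairing $\gamma_i$, and a second passage, if there is one, determines the same pairing. The event that $\gamma$ is a loop is therefore
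\begin{equation}\label{eq:A}
A_\gamma=\{X_i=\gamma_i\text{ for all }i\in\gamma\},
\end{equation}
and $F=\sum_\gamma\I_{A_\gamma}$. Sums over $\gamma$ are restricted to trails with $\BP(A_\gamma)>0$. Let $\ell_i$ be the number of loops visiting $i$. Then
\begin{equation}\label{eq:ell}
\ell_i\in\{1,2\},\qquad\text{and}\qquad F-\ell_i\ \text{ does not depend on }X_i,
\end{equation}
because $F-\ell_i$ counts the loops avoiding $i$. In particular, changing one switch changes $F$ by at most one. Note also that conditioning on the values of some switches gives another switch model on the same graph.

For the interchange process, identify $[0,1)$ with a circle. A trajectory in $[n]\times[0,1)$ moves forward in time and jumps between $u$ and $v$ whenever it meets a point $(\{u,v\},s)$ of $\eta$. The closed trajectories correspond to the cycles of $\pi$. For $x=(\{u,v\},s)$, the difference \eqref{eq:addone} equals $1$ if $(u,s)$ and $(v,s)$ lie on the same closed trajectory, and $-1$ otherwise. During one turn around the circle, the trajectory from a given starting point is a random walk with generator $-\Delta$, where
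$$
(\Delta g)(u):=\sum_{v\neq u}w_{uv}\big(g(u)-g(v)\big).
$$

\begin{lemma}\label{lem:discrete}
For every integer $J\ge2$ one can construct from $\eta$ a permutation $\pi'$, a switch model with $m=Jn(n-1)/2$ switches, and a deterministic set $R$ of $n$ edges, such that $\BP(\pi'\ne\pi)\le W^2/J$ and the following holds. The loops are in bijection with the cycles of $\pi'$, and the length of a cycle is the number of edges of $R$ in the corresponding loop.
\end{lemma}

\begin{proof}
Divide $[0,1)$ into $J$ equal intervals. In each interval, go through the pairs $\{u,v\}$ in a fixed order and insert a switch joining the circles $\{u\}\times[0,1)$ and $\{v\}\times[0,1)$. The switch exchanges the two strands if $\eta$ has a point on $\{u,v\}$ in that interval. Otherwise each strand stays on its circle. These switches are independent. Let $\pi'$ be the ordered product of the exchanges, and let $R$ consist of the edges that cross time $0$. Then $\pi'=\pi$ unless some interval contains two points of $\eta$, which has probability at most $J(W/J)^2$.
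\end{proof}

\section{A second order inequality}\label{sec:second}

\subsection{Sums of decision trees}

Let $X=(X_1,\dots,X_m)$ have independent coordinates, each with finitely many values. A {\em decision tree} queries distinct coordinates one at a time. The next query, and the decision to stop, are functions of the previous answers. The list of queries and answers is its {\em transcript}.

\begin{lemma}\label{lem:trees}
Let $(T_a)$ be a finite family of decision trees such that, for every value of $X$, each coordinate is queried by at most $k$ of them. If $f_a$ is a real function of the transcript of $T_a$, then
$$
\BV\Big(\sum_af_a\Big)\le k^2\sum_a\BV f_a .
$$
\end{lemma}

\begin{proof}
Consider the Doob martingale of $f_a$ along the transcript of $T_a$. Let $d_{a,i}$ be its increment at the query of $X_i$, with $d_{a,i}=0$ if there is no such query. Then
$$
f_a-\BE f_a=\sum_id_{a,i},\qquad\BV f_a=\sum_i\BE d_{a,i}^2 .
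$$
Given the transcript of $T_a$ up to the moment at which it asks for $X_i$, the increment $d_{a,i}$ is a fixed function of $X_i$. This function has mean zero under the law of $X_i$.

Let $q(y):=\sum_{j=0}^{k-1}(2j+1)P_j(1-2y)$, where the $P_j$ are the Legendre polynomials. By orthogonality and $P_j(1)=1$, we have $\int_0^1q(y)P(y)\,\dint y=P(0)$ for every polynomial $P$ of degree less than $k$. Hence
\begin{equation}\label{eq:legendre}
\int_0^1q(y)(1-y)^r\,\dint y=1\quad(0\le r<k),\qquad\int_0^1q(y)^2\,\dint y=q(0)=k^2 .
\end{equation}
Let $U=(U_a)$ be independent uniform variables on $[0,1]$, independent of $X$, and define
$$
Z:=\sum_a\sum_iq(U_a)\,d_{a,i}\,\I\{\text{no tree $T_b$ with $U_b<U_a$ queries }X_i\}.
$$

First fix $X$. If $X_i$ is queried by $T_a$ and by exactly $r$ other trees, then $r<k$, and the indicator has conditional mean $(1-U_a)^r$ given $U_a$. Thus \eqref{eq:legendre} gives
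$$
\BE[Z\mid X]=\sum_a(f_a-\BE f_a).
$$

Now fix $U$, and run the trees one after another in increasing order of $U_a$. The sum $Z$ receives one term each time a coordinate $X_i$ is queried for the first time. At that moment the transcript of the current tree is known, and $X_i$ still has its original law. The terms are therefore martingale differences, and
$$
\BE[Z^2\mid U]\le\sum_aq(U_a)^2\sum_i\BE d_{a,i}^2=\sum_aq(U_a)^2\BV f_a .
$$
The claim follows from \eqref{eq:legendre} and $\BE(\BE[Z\mid X])^2\le\BE Z^2$.
\end{proof}

\subsection{Sums over loops}

We return to a switch model. For a real function $\varphi$ on closed trails, put
$$
\Psi_\varphi:=\sum_\gamma\varphi(\gamma)\I_{A_\gamma},\qquad\|\varphi\|^2:=\sum_\gamma\varphi(\gamma)^2\,\BP(A_\gamma).
$$

\begin{lemma}\label{lem:onescale}
Let $R$ be a set of edges and $k\ge1$ an integer. Assume that $\varphi(\gamma)=0$ unless the number $r_\gamma$ of edges of $R$ in $\gamma$ satisfies $k\le r_\gamma<2k$. Then $\BV\Psi_\varphi\le32e\,\|\varphi\|^2$.
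\end{lemma}

\begin{proof}
Mark each edge of $R$ with probability $\varepsilon=1/(2k)$, independently of the other edges and of $X$. A trail with $k\le r_\gamma<2k$ contains exactly one marked edge with probability
$$
c_\gamma=r_\gamma\varepsilon(1-\varepsilon)^{r_\gamma-1}\ge\tfrac12(1-\varepsilon)^{1/\varepsilon-1}\ge\frac1{2e}.
$$
Fix a direction for every edge. Given the marks, attach to each marked edge $a$ the following tree $T_a$. It follows the loop through $a$ in the direction of $a$, queries the switches that it meets, and stops when it reaches a marked edge. If that edge is $a$ itself, then $T_a$ has traced an entire loop $\gamma$. In this case put $f_a:=\varphi(\gamma)/c_\gamma$, interpreted as $0$ if $\varphi(\gamma)=0$. In all other cases put $f_a:=0$.

In any configuration there are two passages through each switch. A passage can be used only by the trees starting from the nearest marked edge on either side of it along its loop. So each switch is queried by at most four trees. Moreover, averaging $\sum_af_a$ over the marks gives $\Psi_\varphi$. By Jensen's inequality and Lemma \ref{lem:trees},
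$$
\BV\Psi_\varphi\le\BE\BV\Big(\sum_af_a\Bigm|\text{marks}\Big)\le16\,\BE\sum_af_a^2
=16\sum_{\gamma:\,\varphi(\gamma)\ne0}\frac{\varphi(\gamma)^2}{c_\gamma}\,\BP(A_\gamma).
$$
The right-hand side is at most $32e\|\varphi\|^2$.
\end{proof}

From now on, let
$$
\Lambda:=32e\big(1+\log_2(2m)\big),\qquad\Theta:=2\Lambda+3 .
$$

\begin{lemma}\label{lem:frame}
For every function $G$ of $X$ with $\BE G=0$,
$$
\sum_\gamma\BP(A_\gamma)\,\BE[G\mid A_\gamma]^2\le\Lambda\,\BE G^2 .
$$
\end{lemma}

\begin{proof}
Let $R$ be the set of all $2m$ edges. Any $\varphi$ is a sum of at most $1+\log_2(2m)$ functions with disjoint supports, to which Lemma \ref{lem:onescale} applies with $k=1,2,4,\dots$. By the Cauchy--Schwarz inequality, $\BV\Psi_\varphi\le\Lambda\|\varphi\|^2$. For $\varphi(\gamma):=\BE[G\mid A_\gamma]$ this gives
$$
\|\varphi\|^2=\BC(G,\Psi_\varphi)\le(\BE G^2)^{1/2}\Lambda^{1/2}\|\varphi\|,
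$$
as required.
\end{proof}

We can now prove \eqref{eq:intro}.

\begin{theorem}\label{thm:second}
In every switch model,
$$
\sum_{i=1}^m\BV\big(\BE[(F-\BE F)^2\mid X_i]\big)\le\Theta^2\,\BV F .
$$
\end{theorem}

\begin{proof}
Write $\bar F:=F-\BE F$ and $\sigma^2:=\BV F$. Define the centred variables
$$
g_i(X_i):=\BE[\bar F^2\mid X_i]-\sigma^2,\qquad\xi:=\sum_ig_i(X_i).
$$
The left-hand side of the assertion equals both $\BE\xi^2$ and $\BE[\bar F^2\xi]$. Since $\ell_i\in\{1,2\}$, we have $\ell_i^2=3\ell_i-2$, and so
$$
\bar F^2=(\bar F-\ell_i)^2+2\bar F\ell_i-3\ell_i+2 .
$$
By \eqref{eq:ell}, $\bar F-\ell_i$ is independent of $X_i$. Multiply the last display by $g_i(X_i)$, take expectations and sum over $i$. With $Y:=\sum_i\ell_i\,g_i(X_i)$ we obtain
\begin{equation}\label{eq:third}
\BE[\bar F^2\xi]=2\,\BE[\bar FY]-3\,\BE Y .
\end{equation}
The same independence gives $\BE Y=\BE[\bar F\xi]$, so that $|\BE Y|\le\sigma(\BE\xi^2)^{1/2}$.

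Next we group the terms of $Y$ by loops. In view of \eqref{eq:A},
$$
Y=\sum_\gamma\I_{A_\gamma}\sum_{i\in\gamma}g_i(\gamma_i)=\sum_\gamma\I_{A_\gamma}\,\BE[\xi\mid A_\gamma].
$$
The Cauchy--Schwarz inequality and Lemma \ref{lem:frame}, applied to $\bar F$ and to $\xi$, yield
$$
\BE[\bar FY]=\sum_\gamma\BP(A_\gamma)\,\BE[\bar F\mid A_\gamma]\,\BE[\xi\mid A_\gamma]\le\Lambda\,\sigma\,(\BE\xi^2)^{1/2}.
$$
Hence \eqref{eq:third} implies $\BE\xi^2\le\Theta\sigma(\BE\xi^2)^{1/2}$, which is the assertion.
\end{proof}

\section{Proofs of Theorem \ref{thm:interchange} and Theorem \ref{thm:switch}}\label{sec:proofs}

\subsection{Ancillary computations}

Consider a switch model, and write $\mu=\BE F$, $\sigma^2=\BV F>0$ and $\delta=d_K(F)$. Let $(I_1,\dots,I_m)$ be a uniform ordering of $[m]$, independent of $X$. For $0\le t\le m$, let $\cF_t$ be generated by $(I_j,X_{I_j})$, $j\le t$, and set
$$
M_t:=\BE[F\mid\cF_t],\qquad V_t:=\BV(F\mid\cF_t).
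$$
Thus $(M_0,V_0)=(\mu,\sigma^2)$ and $(M_m,V_m)=(F,0)$. For $t<m$ define
$$
a_t:=M_{t+1}-M_t,\qquad Q_t:=\BE[a_t^2\mid\cF_t],\qquad B_t:=\BE[(F-M_t)^2\mid\cF_{t+1}]-V_t .
$$
Both $a_t$ and $B_t$ have conditional mean zero given $\cF_t$, and
\begin{equation}\label{eq:dV}
V_{t+1}-V_t=B_t-a_t^2 .
\end{equation}

\begin{lemma}\label{lem:increments}
For $0\le t<m$,
$$
|a_t|\le1,\qquad\big|V_{t+1}^{1/2}-V_t^{1/2}\big|\le2,\qquad\BE[B_t^2\mid\cF_t]\le\frac{\Theta^2V_t}{m-t}.
$$
\end{lemma}

\begin{proof}
Condition on $\cF_t$ and on $I_{t+1}=i$. Changing $X_i$ changes $F$ by at most one. So the possible values of $M_{t+1}$ lie in an interval of length one, and the possible values of $V_{t+1}^{1/2}$ lie in an interval $[s,s+1]$ with $s\ge0$. The first bound follows. By the law of total variance, $s^2\le V_t\le(s+1)^2+1$, which gives the second.

Given $\cF_t$, the vector $X$ is a switch model, and $I_{t+1}$ is uniform on the $m-t$ unrevealed switches and independent of $X$. Therefore $(m-t)\BE[B_t^2\mid\cF_t]$ is the left-hand side in Theorem \ref{thm:second} for this conditioned model. This proves the third bound.
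\end{proof}

For $\rho>0$ and $z\in\R$, define
$$
h_z(y,v):=\Phi\Big(\frac{z-y}{\sqrt{v+\rho^2}}\Big),\qquad
\delta_\rho:=\sup_{z\in\R}\big|\BE h_z(F,0)-h_z(\mu,\sigma^2)\big| .
$$
We include the proof of the following standard smoothing inequality.

\begin{lemma}\label{lem:smoothing}
We have $\delta\le2\delta_\rho+8\rho/\sigma$.
\end{lemma}

\begin{proof}
Let $E(z):=\BP(F\le z)-\Phi((z-\mu)/\sigma)$, so that $\delta_\rho=\sup_z|\BE E(z-\rho N)|$. Suppose that $\sup E=\delta$; the case $\inf E=-\delta$ is symmetric. Given $\varepsilon>0$, choose $z_0$ with $E(z_0)\ge\delta-\varepsilon$. Then $E\ge\delta-\varepsilon-4\rho/\sigma$ on $[z_0,z_0+4\rho]$, and $E\ge-\delta$ everywhere. Since $\BP(|N|\le2)\ge3/4$,
$$
\delta_\rho\ge\BE E(z_0+2\rho-\rho N)\ge\delta/2-\varepsilon-4\rho/\sigma .
$$
Let $\varepsilon\to0$.
\end{proof}

The next lemma bounds the time that the martingale spends near $z$ with a small remaining variance. Let $H:=\sum_{j=1}^m1/j$ and $\psi(y):=(1+|y|)^{-3}$, and put
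$$
S_t:=\sqrt{V_t+\rho^2},\qquad\psi_t:=\psi\big((z-M_t)/S_t\big).
$$

\begin{lemma}\label{lem:occupation}
For all $\rho\ge1$ and $z\in\R$,
$$
\BE\sum_{t=0}^{m-1}\psi_t\Big(\frac{Q_t}{S_t^3}+\frac1{H(m-t)S_t}\Big)\le C\Big(\frac{\log(2+\sigma)}{\sigma}+\frac\delta\rho\Big).
$$
\end{lemma}

\begin{proof}
For $s\in\{\rho,2\rho,4\rho,\dots\}$ and $A\in\{1,2,4,\dots\}$, consider the events
$$
G_t(s,A):=\{S_t<2s,\ |M_t-z|\le As\}.
$$
Choose $s$ with $s\le S_t<2s$, and then the least $A$ with $|M_t-z|\le As$. For this choice $\psi_t\le CA^{-3}$. Hence the expectation in the lemma is at most
\begin{equation}\label{eq:dyadic}
C\sum_{s,A}A^{-3}\,\BE\sum_{t<m}\I_{G_t(s,A)}\Big(\frac{Q_t}{s^3}+\frac1{H(m-t)s}\Big).
\end{equation}

Fix $s$ and $A$. Let $\tau$ be the first $t<m$ for which $G_t(s,A)$ occurs, with $\tau=m$ if there is none. On $\{\tau<m\}$ we have
$$
\BE\Big[\sum_{\tau\le t<m}Q_t\Bigm|\cF_\tau\Big]=V_\tau\le4s^2 .
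$$
Since also $\sum_{t<m}1/(m-t)=H$, the expectation in \eqref{eq:dyadic} is at most $5\,\BP(\tau<m)/s$. On $\{\tau<m\}$, Chebyshev's inequality gives $\BP(|F-M_\tau|\le4s\mid\cF_\tau)\ge3/4$. Therefore, by the definition of $\delta$,
$$
\BP(\tau<m)\le\tfrac43\,\BP\big(|F-z|\le(A+4)s\big)\le\tfrac43\min\{1,\,5As/\sigma+2\delta\}.
$$
Summing over $A$, we see that \eqref{eq:dyadic} is at most
$$
C\sum_s\Big(\min\Big\{\frac1\sigma,\frac1s\Big\}+\frac\delta s\Big).
$$
At most $C\log(2+\sigma)$ values of $s$ satisfy $s\le\sigma$, and the remaining sums are geometric.
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{thm:switch}]
Let $\kappa:=\Theta\sqrt H$, so that $1\le\kappa\le C(\log m)^{3/2}$. Let $\rho\ge4\kappa$; the constants below do not depend on $\rho$. Fix $z$ and write $h=h_z$. This function satisfies $\partial_vh=\frac12\partial_y^2h$. With $S=\sqrt{v+\rho^2}$, it also satisfies
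$$
|\partial_y^jh(y,v)|\le CS^{-j}\psi\big((z-y)/S\big),\qquad1\le j\le4 .
$$
By Lemma \ref{lem:increments}, on the rectangle with opposite corners $(M_t,V_t)$ and $(M_{t+1},V_{t+1})$ we have $|y-M_t|\le1$ and $|S-S_t|\le2\le S_t/2$. Consequently $|\partial_y^jh|\le CS_t^{-j}\psi_t$ on this rectangle.

Put $b_t:=V_{t+1}-V_t$. By Taylor's formula,
$$
h(M_{t+1},V_{t+1})-h(M_t,V_t)=a_t\,\partial_yh+\tfrac12a_t^2\,\partial_y^2h+b_t\,\partial_vh+\mathcal R_t,
$$
where the derivatives are evaluated at $(M_t,V_t)$ and
$$
|\mathcal R_t|\le C\psi_t\Big(\frac{|a_t|^3+|a_tb_t|}{S_t^3}+\frac{b_t^2}{S_t^4}\Big).
$$
By \eqref{eq:dV}, $\BE[b_t\mid\cF_t]=-Q_t$. So the three explicit terms together have conditional mean $Q_t(\frac12\partial_y^2h-\partial_vh)=0$.

For the remainder we use $b_t=B_t-a_t^2$, $|a_t|\le1$ and $S_t\ge\kappa$, together with $|a_tB_t|\le\kappa a_t^2+B_t^2/\kappa$. This gives
$$
|\mathcal R_t|\le C\psi_tS_t^{-3}\big(\kappa a_t^2+B_t^2/\kappa\big).
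$$
Since $\Theta^2/\kappa=\kappa/H$ and $V_t\le S_t^2$, Lemma \ref{lem:increments} yields
$$
\BE[|\mathcal R_t|\mid\cF_t]\le C\kappa\,\psi_t\Big(\frac{Q_t}{S_t^3}+\frac1{H(m-t)S_t}\Big).
$$
Sum over $t$, apply Lemma \ref{lem:occupation}, and take the supremum over $z$. In combination with Lemma \ref{lem:smoothing}, we obtain an absolute constant $C_1\ge2$ such that
$$
\delta\le C_1\kappa\,\frac{\log(2+\sigma)}\sigma+\frac{C_1\kappa}\rho\,\delta+\frac{8\rho}\sigma .
$$
For $\rho=2C_1\kappa$ the middle term equals $\delta/2$. Hence $\delta\le C\kappa\log(2+\sigma)/\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:interchange}]
For $\sigma\le2$ the bound is trivial if $C$ is large, so assume that $\sigma>2$. Apply Lemma \ref{lem:discrete} with $J=\lceil(n+W)^4\rceil$. Let $F'$ be the number of cycles of $\pi'$, with mean $\mu'$ and variance $\sigma'^2$. Since $F,F'\in[1,n]$, we have $\sigma\le n$ and
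$$
\BP(F\ne F')\le(n+W)^{-2}\le1/\sigma,\qquad\BE(F-F')^2\le n^2(n+W)^{-2}\le1 .
$$
In particular $|\mu-\mu'|\le1$ and $|\sigma-\sigma'|\le1$. The normal distribution functions with parameters $(\mu,\sigma^2)$ and $(\mu',\sigma'^2)$ therefore differ by at most $C/\sigma$, and so $d_K(F)\le d_K(F')+C/\sigma$. Now apply Theorem \ref{thm:switch} to $F'$, noting that $\log m\le C\log(n+W)$ and $\sigma/2\le\sigma'\le3\sigma/2$.
\end{proof}

\section{Lower bounds for variances}\label{sec:variance}

\subsection{The interchange process}

We use the following consequence of the Fock space representation of Last and Penrose \cite{LP}. If $G$ is a square-integrable function of a Poisson process with $\sigma$-finite intensity measure $\nu$, then
\begin{equation}\label{eq:fock}
\BV G\ge\int(\BE D_xG)^2\,\nu(\dint x).
\end{equation}
A direct application to $F$ is not enough, because splittings and mergers may cancel in $\BE D_xF$. We therefore condition first on a thinning of $\eta$.

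\begin{proposition}\label{prop:lower}
For all rates, with $w_*:=\max_uw_u$,
$$
\BV F\ge\frac1{32\max\{1,w_*\}}\sum_{u\in[n]}w_u\,\BP(\pi(u)=u).
$$
\end{proposition}

\begin{proof}
Let $t:=1/(4\max\{1,w_*\})$. Write $\eta=\eta_1+\eta_2$, where $\eta_1$ and $\eta_2$ are independent Poisson processes with intensity measures $(1-t)\lambda$ and $t\lambda$. Applying \eqref{eq:fock} to $\eta_2$, conditionally on $\eta_1$, gives
\begin{equation}\label{eq:thinned}
\BV F\ge\BE\BV(F\mid\eta_1)\ge t\int\BE\big(\BE[D_xF\mid\eta_1]^2\big)\,\lambda(\dint x).
\end{equation}
Fix $x=(\{u,v\},s)$. Let $E_u$ be the event that the trajectory of $\eta_1$ starting at $(u,s)$ is back at $(u,s)$ after one turn. Since $\Delta$ is positive semidefinite,
$$
\BP(E_u)=(e^{-(1-t)\Delta})_{uu}\ge(e^{-\Delta})_{uu}=\BP(\pi(u)=u).
$$
Given $\eta_1$, the number of points of $\eta_2$ met by this trajectory during the turn is Poisson with mean at most $tw_*\le1/4$. Suppose that $E_u$ occurs and that there is no such point. Then the trajectory is also a closed trajectory of $\eta$. It meets time $s$ only at $u$, so it does not contain $(v,s)$, and $D_xF=-1$. Thus, on $E_u$,
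$$
\BE[D_xF\mid\eta_1]\le1-2e^{-1/4}\le-\tfrac12 .
$$
The same holds on the analogous event $E_v$. The integrand in \eqref{eq:thinned} is therefore at least $\frac18(\BP(E_u)+\BP(E_v))$. Integration gives $\BV F\ge\frac t8\sum_uw_u\BP(\pi(u)=u)$.
\end{proof}

\subsection{The mirror model}

\begin{lemma}\label{lem:mirror}
In the mirror model, $\BV F\ge\lfloor L/2\rfloor^2(p/2)^4(1-p/2)$.
\end{lemma}

\begin{proof}
Choose $\lfloor L/2\rfloor^2$ vertex-disjoint unit squares, and distinguish one corner of each. Condition on all other sites. Call a distinguished corner $i$ {\em good} if the mirrors at the other three corners guide the light along the boundary of its square. This has probability $(p/2)^3$.

At a good corner $i$, the two half-edges on the square are joined by a fixed arc. Let $\chi_i$ be the indicator that $X_i$ pairs these two half-edges, so that $\BE\chi_i=p/2$. If $\chi_i=1$, the square is a loop and the other two half-edges at $i$ are joined directly. If $\chi_i=0$, they are joined through the arc. Hence $F-\chi_i$ does not depend on $X_i$. It follows that $F-\sum_{i\text{ good}}\chi_i$ is conditionally independent of the pairings at the good corners. The conditional variance of $F$ is thus at least $(p/2)(1-p/2)$ times the number of good corners. Take expectations.
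\end{proof}

\section{Applications}\label{sec:appl}

We use repeatedly that $\sigma\mapsto\log(2+\sigma)/\sigma$ is decreasing on $(0,\infty)$.

\subsection{Regular graphs and the mirror model}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
Proposition \ref{prop:lower} gives $\BV F\ge f/32$. Since $f=\operatorname{tr}e^{-\Delta}\ge1$ and $n+W\le3nw/2$, the bound on $d_K(F)$ follows from Theorem \ref{thm:interchange}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mirror}]
Combine Lemma \ref{lem:mirror} with Theorem \ref{thm:switch}, where $m=L^2$.
\end{proof}

\subsection{The torus}

The convergence of the variance rests on the following estimate, which holds for all rates and contains no logarithm.

\begin{lemma}\label{lem:long}
For an integer $k\ge1$, let $F_{\ge k}$ be the number of cycles of $\pi$ of length at least $k$. Then $\BV F_{\ge k}\le Cn/k$.
\end{lemma}

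\begin{proof}
Take $\pi'$ and $R$ from Lemma \ref{lem:discrete}. There are at most $n/(2^jk)$ cycles of $\pi'$ with length in $[2^jk,2^{j+1}k)$. By Lemma \ref{lem:onescale}, their number has variance at most $32e\,n/(2^jk)$. Summing the standard deviations over $j\ge0$ proves the claim for $\pi'$. Now let $J\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torus}]
Here $n=L^d$ and $w_u=2d\beta$ for all $u$. The return probability of the random walk on the torus is at least the one on $\Z^d$. For $\beta\ge1$ the latter is at least $c_d\beta^{-d/2}$, with $c_d>0$. Hence $c_dL^d\beta^{-d/2}\le f\le L^d$, and (i) follows from Proposition \ref{prop:regular}.

Now fix $\beta>0$. Since $\BP(\pi(u)=u)\ge e^{-2d\beta}$, Proposition \ref{prop:lower} shows that $\BV F/L^d$ is bounded away from zero. Theorem \ref{thm:interchange} then gives the bound on $d_K(F)$ in (ii).

It remains to prove that $\BV F/L^d$ converges to a finite limit. Fix $k$ and write $F-F_{\ge k}=\sum_v\zeta_v$. Here $\zeta_v$ is the inverse length of the cycle through $v$ if this length is less than $k$, and $\zeta_v=0$ otherwise. Thus $\zeta_v$ is determined by the first $k$ turns of the trajectory from $(v,0)$. These turns stay within distance $r$ of $v$, unless some trajectory that starts at time $0$ within distance $r$ of $v$ makes more than $r/k$ jumps in one turn. The number of jumps in one turn is Poisson with mean $2d\beta$. By a union bound, the exceptional event has probability at most $C'e^{-c'r}$, where $C',c'>0$ depend only on $d$, $\beta$ and $k$.

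Outside this event, $\zeta_v$ agrees with a $[0,1]$-valued function of the points of $\eta$ within distance $r+1$ of $v$. For $L>2r+4$ this function and the law of its argument do not depend on $L$. It follows that $\BC(\zeta_0,\zeta_v)$ converges for each fixed $v\in\Z^d$, and that it decays exponentially in the distance between $0$ and $v$, uniformly in $L$. By translation invariance and dominated convergence, $\BV(F-F_{\ge k})/L^d$ has a finite limit. Finally, Lemma \ref{lem:long} gives
$$
\Big|\big(\BV F/L^d\big)^{1/2}-\big(\BV(F-F_{\ge k})/L^d\big)^{1/2}\Big|\le Ck^{-1/2},
$$
uniformly in $L$. Since $k$ is arbitrary, $\BV F/L^d$ is a Cauchy sequence.
\end{proof}

\end{document}
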